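# The Sample Complexity of Closeness Testing for Histograms in Every Fixed Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ and $q$ be unknown densities on $\mathbb R^d$, each piecewise constant on its own unknown set of $k$ axis-parallel boxes. For every fixed $d$, we show that the number of samples needed to distinguish $p=q$ from $\|p-q\|_1\ge\varepsilon$ is, up to a factor $(k/\varepsilon)^{o(1)}$,

$$
\min\Big\{\frac{k^{4/5}}{\varepsilon^{6/5}},\ \frac{k^{5/6}}{\varepsilon}\Big\}+\frac{\sqrt k}{\varepsilon^2}.
$$

The best previous tester for $d\ge2$ required a common partition. It used about $k^{6/7}\varepsilon^{-\alpha_d}$ samples, with $\alpha_d$ doubly exponential in $d$. The regime $k^{5/6}/\varepsilon$ is new even for $d=1$. We also show that axis-alignment is essential: for histograms on $k$ triangles in the plane, even uniformity testing needs $k^{1-o(1)}/\varepsilon^2$ samples.

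## 1. Introduction

A *box* is a product of intervals. A *$k$-histogram* is a density that is supported on $k$ disjoint boxes and is constant on each. A *closeness tester* receives samples from unknown $p$ and $q$. With probability at least $2/3$, it must accept if $p=q$ and reject if $\|p-q\|_1\ge\varepsilon$. We also use the distance

$$
\|p-q\|_{\mathcal A_k}=\sup\sum_{j=1}^k|p(R_j)-q(R_j)|,
$$

where the supremum is over disjoint boxes $R_1,\dots,R_k$.

### 1.1 Previous results

**One dimension.** Diakonikolas, Kane and Nikishkin [DKN15] gave a tester using $O(k^{4/5}\varepsilon^{-6/5}+\sqrt k\,\varepsilon^{-2})$ samples. In [DKN17] they improved this on bounded discrete domains. They also proved a lower bound of order $m=k^{4/5}\varepsilon^{-6/5}$ on large domains, for histograms with $O(k+m)$ pieces. This applies to $O(k)$-histograms only when $\varepsilon\gtrsim k^{-1/6}$.

**Higher dimensions.** Diakonikolas, Kane and Peebles [DKP19] showed that $\tilde\Theta(\sqrt k/\varepsilon^2)$ samples are necessary and sufficient when one of the two histograms is known. See also [BDF26] for recent identity testers in high dimensions.

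When both are unknown, the best result I know of is due to Diakonikolas, Kane and Liu [DKL24]. They test closeness in $\mathcal A_k$ distance with $\tilde O(k^{6/7}\varepsilon^{-\alpha_d})$ samples, where $\alpha_d=O(d^22^{2^{d+1}})$. They deduce the same bound for two histograms on a *common* partition. They also prove that $\mathcal A_k$ testing needs $\Omega(\min\{k^{6/7}\varepsilon^{-8/7},k\})$ samples when $d\ge2$. So a reduction to general $\mathcal A_k$ testing cannot beat the exponent $6/7$.

### 1.2 New results

Fix $d\ge1$ and $r\ge0$. All constants may depend on them. Let $\mathcal P_k$ be the set of functions $\sum_{j=1}^kP_j\mathbf 1_{R_j}$, where the $R_j$ are bounded boxes, **possibly overlapping**, and the $P_j$ are polynomials of degree at most $r$ in each variable. This class contains histograms, mixtures of uniform distributions on boxes, and piecewise polynomial densities. Put

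$$
m^*(k,\varepsilon)=\min\{k^{4/5}\varepsilon^{-6/5},\ k^{5/6}\varepsilon^{-1}\}+k^{1/2}\varepsilon^{-2}.
$$

Throughout, $k\ge3$ and $0<\varepsilon<1$. Lower bounds assume that $k$ is at least a large constant and $\varepsilon$ is at most a small constant.

**Theorem 1 (main theorem).**

(a) Closeness of any two densities in $\mathcal P_k$ can be tested with $m^*(k,\varepsilon)\cdot Z\cdot\log^{O(1)}(k/\varepsilon)$ samples, where

$$
Z=\exp\big(O((\log k)^{1-1/(d+4)})\big)=k^{o(1)}.
$$

The running time is polynomial in the sample size. For histograms, the factor $Z$ can be dropped if $d=1$ or if the partition is common.

(b) Every closeness tester for $k$-histograms on $\mathbb R^d$ needs $\Omega(m^*(k,\varepsilon))$ samples.

There are thus three regimes, and they are the same in every dimension.

| Range of $\varepsilon$ | Sample complexity |
|---|---|
| $\varepsilon\ge k^{-1/6}$ | $k^{4/5}/\varepsilon^{6/5}$ |
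| $k^{-1/3}\le\varepsilon\le k^{-1/6}$ | $k^{5/6}/\varepsilon$ |
| $\varepsilon\le k^{-1/3}$ | $k^{1/2}/\varepsilon^2$ |

For $\varepsilon=k^{-c}$ with $1/6<c<3/8$, this improves on [DKN15] by a polynomial factor even on the line.

**Theorem 2 (discrete domains).** Closeness of two $k$-histograms on $[n]^d$, with arbitrary partitions, can be tested with $O(k^{2/3}\varepsilon^{-4/3}+k^{1/2}\varepsilon^{-2})\cdot\log^{O(1)}n$ samples.

For $k\le n^d$ this is optimal up to the logarithmic factor, by the lower bound of [CDVV14] for distributions on $k$ points.

**Theorem 3 (arbitrary densities).** For arbitrary densities on $\mathbb R^d$, one can distinguish $p=q$ from $\|p-q\|_{\mathcal A_k}\ge\varepsilon$ with

$$
\tilde O\Big(k^{\frac{2d+2}{2d+3}}\,\varepsilon^{-\frac{2d+4}{2d+3}}+k^{1/2}\varepsilon^{-2}\Big)\quad\text{samples.}
$$

For $d=2$ the first term is $k^{6/7}\varepsilon^{-8/7}$. This matches the lower bound of [DKL24], up to logarithms, in the whole sublinear range $\varepsilon\ge k^{-1/8}$.

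**Theorem 4 (triangles).** Suppose a density on $[0,1]^2$ is piecewise constant on an unknown partition into at most $k$ triangles. Testing whether it is uniform or $\varepsilon$-far from uniform in $L_1$ requires $k\,e^{-O(\sqrt{\log k\log\log k})}/\varepsilon^2$ samples.

Uniform convergence over unions of $k$ triangles gives a tester with $O(k\log k/\varepsilon^2)$ samples. So for triangles, that generic learning bound is essentially optimal.

### 1.3 Idea of the proof

Like [DKL24], we compare $p$ and $q$ on boxes whose coordinates come from samples. Their analysis needs two sample points in a region to expose a discrepancy there. We prove that, for differences of histograms, *one* point is enough.

The proof of this structural fact has three steps:

1. Expand $p-q$ sparsely in a tensor wavelet basis.
2. Use an $L_{1+\alpha}$ potential to find boxes whose discrepancy is not caused by tall, thin spikes.
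3. Apply a lemma about corners of boxes inside each of them.

The term $k^{5/6}/\varepsilon$ comes from a separate observation. The tester can confine its attention to thin slivers of total mass about $k/m$, where $m$ is the sample size. This reduces the noise from $\sqrt m$ to $\sqrt k$.

### 1.4 Results used

For discrete distributions, let $\|p-q\|_{1,k}$ be the sum of the $k$ largest values of $|p(i)-q(i)|$.

**Fact A** [DKN17, Lemma 2.5]. On any finite domain, $O(k^{2/3}\varepsilon^{-4/3}+k^{1/2}\varepsilon^{-2})$ samples suffice to distinguish $p=q$ from $\|p-q\|_{1,k}>\varepsilon$ efficiently.

**Fact B** [DKN17, Theorem 1.3]. Let $m=k^{4/5}\varepsilon^{-6/5}$, with $\varepsilon$ at most a small constant. For sufficiently large $n$, closeness testing of $O(k+m)$-histograms on $[n]$ requires $\Omega(m)$ samples.

**Fact C** [CDVV14]. Closeness testing on $k$ points requires $\Omega(k^{2/3}\varepsilon^{-4/3}+k^{1/2}\varepsilon^{-2})$ samples.

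## 2. Visible boxes

Write $f(A)=\int_Af$, and write $|A|$ for Lebesgue measure. Decompositions into boxes are understood up to null sets. Set

$$
\mu=(p+q)/2,\qquad\sigma=(p-q)/2,\qquad\text{so that } |\sigma|\le\mu .
$$

Let $[x,y]$ denote the box with opposite corners $x$ and $y$, in any orientation. For every bounded box $R$ and every $y\in[-\infty,\infty]^d$,

$$
|\sigma(R)|\le\sum_{v\text{ a corner of }R}|\sigma([v,y])|.\tag{1}
$$

To see this, write $\mathbf 1_{z<b}-\mathbf 1_{z<a}=(\mathbf 1_{z<b}-\mathbf 1_{z<y_i})-(\mathbf 1_{z<a}-\mathbf 1_{z<y_i})$ in each coordinate and expand the product.

**Definition.** Let $c_0=(16d^2)^{-d}$. An open box $B$ is *$(t,\tau)$-visible* if the following holds for every $y\in[-\infty,\infty]^d$ and every $m>0$. With probability at least $c_0\min(1,m\tau)^t$, a Poisson process of intensity $m\mu$ contains points $x^1,\dots,x^d\in B$, not necessarily distinct, such that

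$$
|\sigma([x,y])|\ge\tau\qquad\text{for }x=(x^1_1,\dots,x^d_d).
$$

An open box $B$ is *$\tau$-solid* if, for every measurable $N\subseteq B$ with $|\sigma|(N)\le\tau$, some box $R$ has all its corners in $B\setminus N$ and satisfies $|\sigma(R)|\ge\tau$.

Both properties persist when $\tau$ is decreased.

**Lemma 5.**

(i) A $\tau$-solid box is $(1,2^{-d}\tau)$-visible.

(ii) Every open box $B$ with $\sigma(B)\ne0$ is $(d,2^{-d-1}|\sigma(B)|)$-visible.

*Proof.* (i) Fix $y$ and let $N=\{x\in B:|\sigma([x,y])|\ge2^{-d}\tau\}$. By (1), any box with all corners in $B\setminus N$ has $|\sigma(R)|<\tau$. Solidity therefore gives $\mu(N)\ge|\sigma|(N)>\tau$. The process hits $N$ with probability at least $1-e^{-m\tau}\ge\frac12\min(1,m\tau)$. Take all the $x^i$ equal to such a point.

(ii) Let $D=|\sigma(B)|$. Let $B_i^0$ and $B_i^1$ be the lowest and highest slabs of $B$ in coordinate $i$ having $\mu$-mass $D/(4d)$ each. Independently for each $i$ and each $e\in\{0,1\}$, let $v_i^e$ be the $i$th coordinate of a sample from $\mu$ conditioned on $B_i^e$.

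The box $R=\prod_i[v_i^0,v_i^1]$ always has $|\sigma(R)|\ge D/2$. By (1), there is a fixed $e\in\{0,1\}^d$ such that $v=(v_i^{e_i})_i$ satisfies $|\sigma([v,y])|\ge2^{-d-1}D$ with probability at least $2^{-d}$.

Split the Poisson process into $d$ independent processes of intensity $m\mu/d$. The $i$th hits $B_i^{e_i}$ with probability at least $\min(1,mD)/(8d^2)$. Given that all $d$ do so, choose $x^i$ uniformly among the hits of the $i$th. Then $x$ has the law of $v$. ∎

## 3. The tester

**Proposition 6.** There is a constant $C$ with the following property. Let $t\in\{1,d\}$, let $0<\gamma<1$, and let $m\ge3$ be an integer. Put $K=\min(m,k)$ if $p,q$ are promised to lie in $\mathcal P_k$, and $K=m$ otherwise. Suppose

$$
m\ge k^{2/3}\gamma^{-4/3}+k^{1/2}\gamma^{-2},\qquad(m\gamma)^{t+2}\ge(C\log m)^C\,k^{t+1}\sqrt K.\tag{2}
$$

Then there is a tester using $m\log^{O(1)}m$ samples and $m^{O(1)}$ time which, with probability at least $2/3$:

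- accepts if $p=q$;
- rejects if there are at most $k$ disjoint boxes $B_j$, each $(t,\tau_j)$-visible, with $\sum_j\tau_j\ge\gamma(1+\ln k)$.

*Proof.* Let $\Lambda=\lceil C_1\log m\rceil$ for a large constant $C_1$.

**The grid.** Draw $m$ samples from $\mu$. In each coordinate they cut the line into $m+1$ *gaps*. Divide every bounded gap into $m$ intervals of equal length. These intervals and the two unbounded gaps are the *fine intervals*, and their endpoints are the *grid points*. A *grid box* is a box each of whose sides is a union of fine intervals.

At level $j=0,1,\dots$, group the fine intervals into *blocks* of $2^j$ consecutive ones, the last block possibly shorter. There are at most $\Lambda$ levels. Any union of consecutive fine intervals is a disjoint union of blocks, with at most two per level. Choosing one level for each coordinate gives one of at most $\Lambda^d$ *block partitions* of $\mathbb R^d$. Dyadic coverings of this kind were used in [DKP19, DKL24].

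**Test 1.** For each block partition, apply Fact A to the induced distributions, with parameters $2^dk$ and $\gamma/(4\Lambda^d)$. Amplify so that the total error probability is at most $0.01$, and reject if any run rejects. By (2), this uses $m\log^{O(1)}m$ samples.

**Test 2.** Draw a Poisson process $Y$ of intensity $m\mu$. For each $x\in Y$ and each $i$, the number $x_i$ splits its fine interval into two *slivers*. Almost surely, a sliver determines its point of $Y$. Let $\mathcal F$ be the family of boxes in which every side is a block or a sliver, and at least one side is a sliver.

Draw fresh Poisson processes $N_p,N_q$ of intensities $mp,mq$. For $A\in\mathcal F$ put $U_A=(N_p(A)-N_q(A))/2$. Let $U'$ be an independent copy of $U$ for the same family $\mathcal F$. Reject if

$$
T:=\sum_{A\in\mathcal F}U_AU'_A>10V\sqrt K,
$$

where $V=\Lambda^{O(1)}$ is specified below. Accept if neither test rejects. The Poisson sample sizes can be capped at $O(m)$ with an additional error of $0.01$.

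**The noise in Test 2.** With probability at least $0.99$, every gap has marginal $\mu$-mass at most $\Lambda/m$. Fix a grid with this property. By a Poisson tail bound, with probability at least $0.99$ every gap contains the coordinates of at most $3\Lambda$ points of $Y$. On this event:

- every $A\in\mathcal F$ has $\mu(A)\le\Lambda/m$;
- almost every point lies in at most $(4\Lambda)^d$ members of $\mathcal F$;
- $\mu(\bigcup\mathcal F)=O(\Lambda^2K/m)$.

The first two statements are immediate, as is the third when $K=m$.

Suppose instead that $K=k$ and $p,q\in\mathcal P_k$. In each coordinate, all but at most $4k+2$ gaps are bounded intervals on which the marginal of $\mu$ is a polynomial of degree at most $r$. The exceptional gaps have total mass $O(k\Lambda/m)$. On any other gap, the marginal is at most a constant times its average, so each fine interval has mass $O(\Lambda/m^2)$. At most $|Y|=O(m\Lambda)$ fine intervals contain slivers. This proves the third statement.

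Condition on such a $Y$. The vector $U$ has mean $a_A=m\sigma(A)$ and covariance $\Sigma_{AA'}=\frac m2\mu(A\cap A')$. Bounding row sums gives $\|\Sigma\|\le\Lambda(4\Lambda)^d$. Also, $\operatorname{tr}\Sigma=O(\Lambda^{d+2}K)$. Therefore

$$
\mathbb ET=W:=m^2\sum_{A\in\mathcal F}\sigma(A)^2,\qquad
\operatorname{Var}T=\operatorname{tr}\Sigma^2+2a^{\top}\Sigma a\le V(K+W)
$$

for a suitable $1\le V=O(\Lambda^{2d+3})$. By Chebyshev's inequality, Test 2 rejects with probability at most $0.01$ if $p=q$. It rejects with probability at least $0.99$ if $W\ge1000V\sqrt K$. In particular, the acceptance guarantee holds.

**Soundness.** Sort the $\tau_j$ in decreasing order. Since $\sum_{s\le k}1/s\le1+\ln k$, some $s\le k$ has $\tau_s\ge\tau:=\gamma/s$. So we have $s$ disjoint $(t,\tau)$-visible boxes. Call one of them *caught* if it contains a grid box $R$ with $|\sigma(R)|\ge\tau/2$. This depends on the grid but not on $Y$.

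*Case 1: at least $s/2$ boxes are caught.* Decompose their grid boxes into products of blocks. This uses at most $2^ds$ distinct cells from each block partition. The values $|\sigma(\text{cell})|$ sum to at least $\gamma/4$. Hence some block partition has $\|p-q\|_{1,2^dk}\ge\gamma/(2\Lambda^d)$, and Test 1 rejects.

*Case 2: at least $s/2$ boxes are not caught.* For each uncaught $B=\prod_iB_i$, define $y$ as follows. If $B_i$ contains a grid point, let $y_i$ be one. Otherwise $B_i$ lies in a single fine interval, and $y_i$ is the right endpoint of that interval.

Say that $B$ *succeeds* if $Y$ provides points as in the definition of visibility, for this $y$. These events are independent, because the boxes are disjoint.

Suppose $B$ succeeds, with resulting point $x$. Each interval $[x_i,y_i]$ is the union of a sliver from a point of $Y\cap B$ and a possibly empty grid interval $J_i\subseteq B_i$. Since $B$ is not caught,

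$$
\Big|\sigma\Big([x,y]\setminus\prod_iJ_i\Big)\Big|\ge\tau/2.\tag{3}
$$

The set in (3) is a disjoint union of at most $(2\Lambda+1)^d$ members of $\mathcal F$. All their slivers come from $Y\cap B$, so different boxes $B$ give different members. By Cauchy–Schwarz, each success contributes at least $(m\tau/2)^2/(2\Lambda+1)^d$ to $W$.

The set in (3) also lies in $d$ slabs of mass at most $\Lambda/m$ each. Since success has positive probability, it follows that $m\tau\le2d\Lambda$. The expected number of successes is therefore at least

$$
\nu:=\frac{c_0s}2\Big(\frac{m\tau}{2d\Lambda}\Big)^t .
$$

By (2) and $s\le k$,

$$
\nu\,(m\tau)^2=\Omega(\Lambda^{-t})\frac{(m\gamma)^{t+2}}{s^{t+1}}\ge\Omega(\Lambda^{-t})(C\log m)^C\sqrt K .
$$

Take $C$ large. Since $m\tau\le2d\Lambda$, we get $\nu\ge100$. By Chernoff's bound, there are at least $\nu/2$ successes with probability at least $0.99$. The last display then gives $W\ge1000V\sqrt K$, so Test 2 rejects with probability at least $0.99$. The failure probabilities sum to less than $1/3$. ∎

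## 4. A corner lemma

A set of positive measure contains the corners of a large box. This principle underlies the sublevel set estimates of Carbery, Christ and Wright [CCW99]. We need a version for signed functions, in which the box must have a large integral.

**Lemma 7.** For $0<\theta\le1/2$ there is $\rho(\theta)\ge\exp(-O(\log^{d+2}(1/\theta)))$ with the following property. Let $g$ be integrable on $[0,1]^d$, with $g\le1$ and $\int g\ge\theta$. Let $N$ be measurable with $\int_N\max(g,0)\le\rho(\theta)$. Then some box $R$ has all its corners in $(0,1)^d\setminus N$ and satisfies $g(R)\ge\rho(\theta)$.

*Proof.* Set

$$
\kappa=(\theta/4)^{2^d},\qquad v=\Big(\frac{\kappa}{4d}\Big)^d,\qquad n=\Big\lceil\frac{8d}{\theta v}\Big\rceil,\qquad\delta=\frac1{8(1+2\ln n)^d}.
$$

Define $\beta$ by $n^{d\beta}=1+\delta$, and put $\rho=\theta^{1/\beta}\,\theta v/4$. Since $1/\beta=O(\log^{d+1}(1/\theta))$, this $\rho$ has the stated size.

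*Step 1: pass to an extremal box.* Choose a box $B_0\subseteq[0,1]^d$ maximizing $\phi(B)=|B|^{\beta-1}g(B)$. A maximizer exists because $\phi(B)\le|B|^\beta$, $\phi([0,1]^d)\ge\theta$, and $\phi$ is continuous on nondegenerate boxes. The same inequalities give $|B_0|\ge\theta^{1/\beta}$ and $\bar g:=g(B_0)/|B_0|\ge\theta$.

Rescale $B_0$ to the unit cube. Now $\int_N\max(g,0)\le\theta/4$, and it suffices to find $R$ with $g(R)\ge\theta v/4$.

Divide the cube into $n^d$ equal open cells, indexed by $c\in[n]^d$. By maximality, the average $g_c$ of $g$ on a cell is at most $n^{d\beta}\bar g=(1+\delta)\bar g$. So the deficits $u(c)=(1+\delta)\bar g-g_c$ are nonnegative and have average $\delta\bar g$.

*Step 2: find good cells.* Define

$$
u^*(c)=\sum_{c'}u(c')\prod_{i=1}^d\frac1{1+|c_i-c'_i|}.
$$

The average of $u^*$ is at most $(1+2\ln n)^d\delta\bar g=\bar g/8$. Call $c$ *good* if $u^*(c)\le\bar g/2$. At most a quarter of the cells are not good. Hence the union $G$ of the good cells satisfies

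$$
g(G)\ge\bar g-(1+\delta)\bar g/4\ge\theta/2.
$$

A box of cells containing both $c$ and $c'$ has at least $\prod_i(1+|c_i-c_i'|)$ cells. So the average of $u$ on any box of cells containing $c$ is at most $u^*(c)$. Consequently, $g$ has average at least $\bar g/2\ge\theta/2$ on every box of cells that contains a good cell.

*Step 3: find the corners.* Let $E=G\setminus N$. Since $g\le1$, we have $|E|\ge g(E)\ge\theta/4$. Apply Cauchy–Schwarz once in each coordinate. This shows that the pairs $(x,y)$ for which all $2^d$ corners of $[x,y]$ lie in $E$ have measure at least $|E|^{2^d}\ge\kappa$.

The pairs with $|x_i-y_i|<\kappa/(4d)$ for some $i$ have measure at most $\kappa/2$. So there is a box $R$ with all corners in $E$ and $|R|\ge v$.

Let $R^+$ be the smallest box of cells containing $R$. It contains a good cell, and $|R^+\setminus R|\le2d/n$. Using $g\le1$ again,

$$
g(R)\ge g(R^+)-2d/n\ge\theta v/2-\theta v/4=\theta v/4.\qquad∎
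$$

## 5. The structure theorem

**Theorem 8.** For every nonzero $\sigma\in\mathcal P_k$ there are at most $4^dk$ disjoint boxes $B_j$, each $\tau_j$-solid, such that

$$
\sum_j\tau_j\ge\|\sigma\|_1\exp\big(-O((\log k)^{1-1/(d+4)})\big).
$$

Write $\sigma=\sum_jP_j\mathbf 1_{R_j}$. In each coordinate, choose $2^\ell+1$ breakpoints that include all endpoints of the sides of the $R_j$. Build a complete binary tree on the $2^\ell$ resulting intervals, with levels $0$ (the root) to $\ell$. Put $L=\ell+1$.

A *tree box* is a product of tree intervals, and its *shape* is its vector of levels. Each of the $L^d$ shapes partitions the root box, to which we restrict attention. These trees are used only in the analysis.

For a box $Q$, let

$$
a(Q)=\max\{|\sigma(B)|:B\subseteq Q\text{ a box}\}.
$$

The next lemma rests on the familiar sparsity of step functions in the Haar basis, which was used for distribution learning in [CLM20], among other places.

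**Lemma 9.** There is a family $\mathcal S$ of tree boxes, with at most $4^dk$ of each shape, such that almost everywhere

$$
|\sigma|\le C_2\sum_{Q\in\mathcal S}\frac{a(Q)}{|Q|}\mathbf 1_Q .
$$

Here $C_2\ge1$ is a constant. When $r=0$, one may replace $a(Q)$ by $|\sigma(Q)|$.

*Proof.* In one coordinate, let $\Pi_l$ be the orthogonal projection onto functions that are polynomials of degree at most $r$ on each level-$l$ interval. Set $\Pi_{-1}=0$.

For a side $J$ of some $R_j$, let $\mathcal S(J)$ consist of the root and the children of all tree intervals that have an endpoint of $J$ in their interior. This family has at most four intervals per level and is closed under taking ancestors. If $\deg f\le r$, then $(\Pi_l-\Pi_{l-1})(f\mathbf 1_J)$ vanishes outside the level-$l$ members of $\mathcal S(J)$.

For each $R_j=\prod_iJ_i$, put into $\mathcal S$ all products $\prod_iI_i$ with $I_i\in\mathcal S(J_i)$.

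For a shape $\mathbf l$, let $\Pi_{\mathbf l}=\bigotimes_i\Pi_{l_i}$ and $\Delta_{\mathbf l}=\bigotimes_i(\Pi_{l_i}-\Pi_{l_i-1})$. Telescoping gives $\sigma=\sum_{\mathbf l}\Delta_{\mathbf l}\sigma$. Let $Q_{\mathbf l}(x)$ be the box of shape $\mathbf l$ containing $x$.

Expanding the $P_j$ into monomials shows that $\Delta_{\mathbf l}\sigma(x)\ne0$ only if $Q_{\mathbf l}(x)\in\mathcal S$. In that case every coarser tree box containing $x$ is also in $\mathcal S$. Each projection occurs in at most $2^d$ of the differences, so

$$
|\sigma(x)|\le2^d\sum_{\mathbf l:\,Q_{\mathbf l}(x)\in\mathcal S}|\Pi_{\mathbf l}\sigma(x)|.
$$

Let $Q=Q_{\mathbf l}(x)$. If $r=0$, then $\Pi_{\mathbf l}\sigma(x)=\sigma(Q)/|Q|$, and we are done.

In general, the projection kernel on an interval $I$ is $1/|I|$ times a rescaling of a fixed polynomial. For fixed $x_i\in I$, its supremum and total variation are $O(1/|I|)$. It is therefore a superposition of indicators of subintervals of $I$, with total absolute weight $O(1/|I|)$. Taking products gives $|\Pi_{\mathbf l}\sigma(x)|=O(a(Q)/|Q|)$. ∎

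*Proof of Theorem 8.* Normalize so that $\|\sigma\|_1=1$, and take $\ell=\lceil\log_22k\rceil$. Remove from $\mathcal S$ the boxes with $a(Q)=0$.

*Step 1: change the reference measure.* The lengths of the tree intervals are arbitrary, so we replace Lebesgue measure by a better product measure.

In coordinate $i$, let $u_l$ be the density that is uniform on each level-$l$ interval and gives it mass $2^{-l}$. Put $w_i=\frac1L\sum_{l=0}^{\ell}u_l$. The average of $u_{l'}$ on the level-$l$ interval containing $z$ is $u_{\min(l,l')}(z)\le Lw_i(z)$.

Hence the probability density $w(x)=\prod_iw_i(x_i)$ satisfies, for every tree box $Q$ and almost every $x\in Q$,

$$
\frac{w(Q)}{|Q|}\le L^dw(x),\qquad w(Q)\ge\frac1H,\qquad\text{where }H=(L2^\ell)^d.
$$

Let $h=|\sigma|/w$ and $b_Q=a(Q)/w(Q)$, so that $b_Q\le H$. Lemma 9 gives

$$
h\le C_2L^d\sum_{Q\in\mathcal S}b_Q\mathbf 1_Q\le C_2L^{2d}\max_{Q\in\mathcal S}b_Q\mathbf 1_Q.\tag{4}
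$$

*Step 2: discard spiky boxes.* Set

$$
\alpha=L^{-1/(d+3)},\qquad A=(C_2L^{2d})^2,\qquad M=(4AL^d)^{1/\alpha},\qquad\Psi=\int h^{1+\alpha}w .
$$

The function $h$ is bounded and $\int hw=1$. So $1\le\Psi<\infty$ by Jensen's inequality. Raising (4) to the power $1+\alpha$ and integrating against $w$ gives

$$
\sum_{Q\in\mathcal S}b_Q^\alpha\,a(Q)\ge\Psi/A.\tag{5}
$$

Call $Q$ *spiky* if $|\sigma|(Q\cap\{h>Mb_Q\})>a(Q)/2$. A spiky box has $\int_Qh^{1+\alpha}w\ge(Mb_Q)^\alpha a(Q)/2$. Almost every point lies in $L^d$ tree boxes, so

$$
\sum_{Q\text{ spiky}}b_Q^\alpha\,a(Q)\le2M^{-\alpha}L^d\Psi=\frac{\Psi}{2A}.
$$

Subtract this from (5), and use $b_Q\le H$ and $\Psi\ge1$. It follows that, for some shape, the family $\mathcal S'$ of non-spiky members of $\mathcal S$ with that shape satisfies

$$
\sum_{Q\in\mathcal S'}a(Q)\ge\frac1{2AL^dH^\alpha}.\tag{6}
$$

The boxes of $\mathcal S'$ are disjoint, and there are at most $4^dk$ of them.

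*Step 3: every non-spiky box contains a solid box.* Let $Q\in\mathcal S'$, and choose an open box $B\subseteq Q$ with $|\sigma(B)|=a(Q)$. By symmetry, assume $\sigma(B)>0$. On $B$, define

$$
g=\min\Big\{1,\frac{\sigma}{Mb_Qw}\Big\},\qquad\pi=\frac{w}{w(B)},\qquad\lambda=Mb_Q\,w(B).
$$

Then $\lambda g\pi=\min\{\sigma,Mb_Qw\}$. In particular,

$$
\lambda g\pi\le\sigma,\qquad\lambda\max(g,0)\,\pi\le|\sigma|.\tag{7}
$$

Since $Q$ is not spiky, $\lambda\int_Bg\pi\ge a(Q)/2$. As $g\le1$, this gives $\lambda\ge a(Q)/2$. As $\lambda\le Ma(Q)$, it also gives $\int_Bg\pi\ge\theta:=1/(2M)$.

The density $\pi$ is a positive product density on $B$. Its marginal distribution functions map $B$ onto the open unit cube. This map sends $\pi$ to Lebesgue measure and preserves boxes and their corners. So Lemma 7 and (7) show that $B$ is $\lambda\rho(\theta)$-solid, and hence $\frac12\rho(\theta)a(Q)$-solid.

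By (6), these solidity parameters sum to at least $\rho(\theta)/(4AL^dH^\alpha)$. The logarithm of the reciprocal of this quantity is

$$
O\big(\alpha L+(\alpha^{-1}\log L)^{d+2}\big)=O\big(L^{1-1/(d+3)}\log^{d+2}L\big)=O\big(L^{1-1/(d+4)}\big).\qquad∎
$$

## 6. Proofs of Theorems 1–3

We first solve condition (2). Up to logarithmic factors, its second inequality asks for the following.

| $t$ | $K$ | Required $m$ |
|---|---|---|
| $1$ | $m$ | $k^{4/5}\gamma^{-6/5}$ |
| $1$ | $k$ | $k^{5/6}\gamma^{-1}$ |
| $d$ | $m$ | $k^{(2d+2)/(2d+3)}\gamma^{-(2d+4)/(2d+3)}$ |

The term $k^{2/3}\gamma^{-4/3}$ in the first inequality never dominates. For $\gamma\ge k^{-1/4}$ it is at most each entry of the table. For $\gamma\le k^{-1/4}$ it is at most $k^{1/2}\gamma^{-2}$.

**Proof of Theorem 1(a).** If $\|p-q\|_1\ge\varepsilon$, then $\sigma\in\mathcal P_{2k}$ and $\|\sigma\|_1\ge\varepsilon/2$. By Theorem 8 and Lemma 5(i), there are at most $k'=2\cdot4^dk$ disjoint $(1,\tau_j)$-visible boxes with $\sum_j\tau_j\ge\gamma(1+\ln k')$, where

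$$
\gamma=\varepsilon\exp\big(-O((\log k)^{1-1/(d+4)})\big).
$$

Apply Proposition 6 with $k'$, $t=1$ and $K=\min(m,k')$. By the first two rows of the table, $m^*(k',\gamma)\log^{O(1)}(k/\gamma)$ samples suffice. This is the claimed bound.

If $p$ and $q$ are histograms on a common partition, or histograms on the line, then $\sigma$ is supported on $O(k)$ disjoint boxes and is constant on each. Lemma 7 with $g\equiv1$ shows that each such box $B$ is $\Omega(|\sigma(B)|)$-solid. So we may take $\gamma=\Omega(\varepsilon/\log k)$. ∎

**Proof of Theorem 1(b).** Replace each $i\in[n]$ by the uniform distribution on $(i-1,i)\times(0,1)^{d-1}$. This embeds discrete histograms in $\mathbb R^d$ and preserves distances. Fact C then gives the bound $\Omega(\sqrt k/\varepsilon^2)$.

Let $k_1=\lfloor ck\rfloor$ for a small constant $c$, and let $\varepsilon_1=k_1^{-1/6}$. If $\varepsilon\ge\varepsilon_1$, then $k_1^{4/5}\varepsilon^{-6/5}\le k_1$. So the instances in Fact B, with parameter $k_1$, have at most $k-1$ pieces. They give the bound $\Omega(k^{4/5}\varepsilon^{-6/5})$. In particular, $\Omega(k)$ samples are needed at distance $\varepsilon_1$.

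If $\varepsilon<\varepsilon_1$, put $\lambda=\varepsilon/\varepsilon_1$. Let $u$ be uniform on a fixed box disjoint from the domain of those instances. Map an instance $(p,q)$ for distance $\varepsilon_1$ to

$$
\big(\lambda p+(1-\lambda)u,\ \ \lambda q+(1-\lambda)u\big).
$$

This is a pair of $k$-histograms and an instance for distance $\varepsilon$. Simulating $m$ samples from each new density uses $2\lambda m$ original samples in expectation. By constant-factor amplification and Markov's inequality, a tester with $m$ samples yields one for the original problem with $O(\lambda m)$ samples. Hence $m=\Omega(k/\lambda)=\Omega(k^{5/6}/\varepsilon)$. ∎

**Proof of Theorem 2.** Identify the points of $[n]^d$ with unit cubes. Apply Lemma 9 with $r=0$ to $p-q\in\mathcal P_{2k}$, using the breakpoints $0,1,\dots,2^\ell$ with $\ell=\lceil\log_2n\rceil$. These trees are known to the tester.

Suppose $\|p-q\|_1\ge\varepsilon$. Integrating the inequality of Lemma 9 shows that, for one of the $L^d$ shapes, the induced distributions satisfy $\|p-q\|_{1,2\cdot4^dk}=\Omega(\varepsilon/L^d)$. Run the tester of Fact A on every shape, with error probability $1/(3L^d)$ each. ∎

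**Proof of Theorem 3.** Suppose $\|p-q\|_{\mathcal A_k}\ge\varepsilon$. Lemma 5(ii) gives at most $k$ disjoint $(d,\tau_j)$-visible boxes with $\sum_j\tau_j=\Omega(\varepsilon)$. Apply Proposition 6 with $t=d$, $K=m$ and $\gamma=\Theta(\varepsilon/\log k)$, and use the third row of the table. ∎

## 7. Triangles: proof of Theorem 4

We hide the perturbation in a random family of non-crossing thin strips, chosen so that two independent families rarely share a strip. The use of unpredictable random paths in a second-moment lower bound follows [BPP98, ACHZ08].

**Parameters.** Let $\ell=\lceil\sqrt{\log k/\log\log k}\,\rceil$, and let $a$ be the largest integer with $8(2\ell a)^\ell\le k$. For large $k$ we have $a\ge1$. Put $b=2\ell a$ and $n=b^\ell$. Then $2^{-\ell}k/8\le n\le k/8$ and $b\le k^{1/\ell}$.

**Orthogonal strips.** Let $\chi=\mathbf 1_{[0,1/2)}-\mathbf 1_{[1/2,1)}$. For $i,j\in\{0,\dots,n-1\}$, define on $[0,1]^2$

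$$
\psi_{ij}(u,v)=\chi\big(nv-(1-u)i-uj\big).
$$

This function has integral zero. It equals $\pm1$ on a parallelogram of area $1/n$ that joins the left and right sides of the square, and it vanishes elsewhere.

Let $\Gamma(x)=\int\chi(z)\chi(z+x)\,dz$. Then

$$
\int\psi_{ij}\psi_{i'j'}=\frac1n\int_0^1\Gamma\big((1-u)(i-i')+u(j-j')\big)\,du .
$$

The function $\Gamma$ is even, vanishes for $|x|\ge1$, and has integral zero. So its integral between any two integers is zero, and it vanishes at every nonzero integer. It follows that distinct $\psi_{ij}$ are orthogonal. Each has squared norm $1/n$.

**A random non-crossing family.** Let $G_0=\{(0,0)\}$. To generate $G_l$, choose an offset $o$ uniformly from $\{1,\dots,a\}$, take independent copies $G_{l-1}^{(c)}$ of $G_{l-1}$, and set

$$
G_l=\bigcup_{c=0}^{b-a-1}\Big(b^{l-1}(c,\,c+o)+G^{(c)}_{l-1}\Big).
$$

The set $G=G_\ell\subseteq\{0,\dots,n-1\}^2$ is a chain that increases strictly in both coordinates. Its strips are therefore disjoint. Its size is $(b-a)^\ell=n(1-\frac1{2\ell})^\ell\ge n/2$.

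For $\varepsilon\le1/2$ and independent uniform signs $\xi_{ij}$, let

$$
f=1+2\varepsilon\sum_{(i,j)\in G}\xi_{ij}\psi_{ij}.
$$

This is a density with $\|f-1\|_1\ge\varepsilon$. It is piecewise constant on at most $3n+1$ trapezoids, some possibly degenerate. Hence it is piecewise constant on at most $8n\le k$ triangles.

**The second moment.** Let $D$ be the chi-square divergence of the law of $m$ samples from the random $f$, relative to the law of $m$ uniform samples. Let $(f',G',\xi')$ be an independent copy of $(f,G,\xi)$. Orthogonality gives

$$
1+D=\mathbb E\Big(\int ff'\Big)^m\le\mathbb E\exp\Big(\frac{4m\varepsilon^2}n\sum_{(i,j)\in G\cap G'}\xi_{ij}\xi'_{ij}\Big)\le\mathbb E\,e^{\lambda|G\cap G'|},\qquad\lambda=\frac{8m^2\varepsilon^4}{n^2}.
$$

Put $z_l=\mathbb E\,e^{\lambda|G_l\cap G'_l|}-1$. Different offsets give disjoint sets, so

$$
z_l=\frac{(1+z_{l-1})^{b-a}-1}{a}\le\frac{2b}{a}z_{l-1}=4\ell z_{l-1}\qquad\text{whenever }bz_{l-1}\le1 .
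$$

Suppose $\lambda\le1/(20b(4\ell)^\ell)$. Then $z_0=e^\lambda-1\le2\lambda$. By induction, $z_l\le2\lambda(4\ell)^l\le1/(10b)$ for all $l\le\ell$. Thus $D\le1/10$, and the total variation distance between the two laws is at most $\sqrt D/2<1/3$.

Any tester therefore needs

$$
m=\Omega\Big(\frac{n}{\varepsilon^2\sqrt{b(4\ell)^\ell}}\Big)=\frac{k}{\varepsilon^2}\,e^{-O(\sqrt{\log k\log\log k})}.\qquad∎
$$

## 8. What remains open

I do not know whether the factor $k^{o(1)}$ in Theorem 1 can always be made polylogarithmic. For arbitrary densities, [DKL24] conjecture that the dependence on $\varepsilon$ in $\mathcal A_k$ testing is a polynomial whose degree does not depend on $d$. Theorem 3 achieves this together with the optimal exponent $6/7$ of $k$ when $d=2$. For $d\ge3$ it has a larger exponent of $k$, so the conjecture with exponent $6/7$ is not settled here.
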